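\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prop}[lma]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{pbmintro}[thmintro]{Problem}
\newtheorem{df}[lma]{Definition}
\newtheorem{constr}[lma]{Construction}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\title[Classifiable $C^*$-algebras as crossed products]{Every unital, stably finite, classifiable $C^*$-algebra is a crossed product}
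\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which unital classifiable $C^*$-algebras arise from actions of amenable groups on compact spaces: stable finiteness is the only restriction. Moreover, a single group suffices. We construct a countable, torsion-free, locally solvable group $G$ such that every unital, stably finite, classifiable $C^*$-algebra is isomorphic to $C(X)\rtimes G$ for a free, minimal, almost finite action of $G$ on a one-dimensional continuum $X$.

In particular, the Jiang--Su algebra is the crossed product of a free minimal action, and every algebra in the class has an untwisted principal \'etale groupoid model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let us call a $C^*$-algebra \emph{classifiable} if it is unital, simple, separable, nuclear and $\cZ$-stable, and satisfies the UCT. The name refers to the outcome of Elliott's programme. We recall it in the form given in \cite{CGSTW}, where an account of its history can also be found.

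\begin{thm*}[Classification]
A classifiable $C^*$-algebra $A$ is determined up to isomorphism by the tuple $\big(K_0(A),[1_A],K_1(A),T(A),\rho_A\big)$, where $T(A)$ is the simplex of tracial states and $\rho_A\colon K_0(A)\to\Aff(T(A))$ is the pairing map.
\end{thm*}

Topological dynamics has become a major supplier of such algebras. After the work of Toms and Winter \cite{TW} and of Elliott and Niu \cite{EN} on minimal homeomorphisms, Kerr \cite{Ker} introduced almost finiteness as a route to $\cZ$-stability for free actions of amenable groups. Free actions on finite-dimensional spaces were shown to be almost finite by Kerr and Naryshkin \cite{KN} for elementary amenable groups, and by Glasner and Liu \cite{GL} for all amenable groups. Gardella, Geffen, Gesing, Kopsacheilis and Naryshkin \cite{GGGKN} carried the theory over to essentially free actions. They also proved classifiability for Joseph's allosteric actions \cite{Jos}, which are minimal and topologically free without being essentially free.

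These results place crossed products inside the classifiable class. The present paper asks how much of the class they fill.

\begin{pbmintro}\label{pbm}
Which classifiable $C^*$-algebras have the form $C(X)\rtimes G$, for an action of a countable amenable group $G$ on a compact metrizable space $X$?
\end{pbmintro}

An invariant measure gives a trace, so such an algebra is stably finite. For the most familiar groups there are further restrictions. If $G$ maps onto $\Z$, then the Pimsner--Voiculescu sequence shows that $K_1(C(X)\rtimes G)\neq0$. If $G$ has torsion or $X$ is disconnected, then the crossed product has nontrivial projections. Each of these conditions excludes the Jiang--Su algebra $\cZ$ itself.

Earlier realization theorems therefore allow more general objects than group actions on spaces. Deeley, Putnam and Strung \cite{DPS1} obtained $\cZ$ by breaking an orbit of a minimal homeomorphism of a space with the cohomology of a point, and they realized many other invariants by orbit breaking in \cite{DPS2}. Li \cite{Li1} proved that every stably finite classifiable $C^*$-algebra comes from a \emph{twisted} principal \'etale groupoid, and he later constructed such models with connected unit space \cite{Li2}. Curda, Hua and Slutsky \cite[Section~9]{CHS} used torsion-free, amenable, acyclic groups to write every classifiable algebra as the crossed product of an outer action on a \emph{simple} algebra.

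Our main result is a complete answer to Problem~\ref{pbm}.

\begin{thmintro}\label{thm:main}
There is a countable, torsion-free, locally solvable group $G$ with the following property. For every stably finite classifiable $C^*$-algebra $A$, there is a free, minimal, almost finite action of $G$ on a compact, connected, metrizable space $X$ of covering dimension one such that
\[
A\cong C(X)\rtimes G.
\]
\end{thmintro}

The dimension cannot be lowered, since $X$ has to be connected when $A=\cZ$. As far as we know, already this special case is new.

\begin{corintro}\label{cor:Z}
The Jiang--Su algebra, and every unital, simple, infinite-dimensional AF-algebra, is the crossed product of a free minimal action of a torsion-free amenable group on a continuum.
\end{corintro}

The transformation groupoid of a free action is principal. Hence the twist in Li's theorem can always be dispensed with in the unital case.

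\begin{corintro}\label{cor:groupoid}
Every stably finite classifiable $C^*$-algebra is the untwisted $C^*$-algebra of a minimal, principal, amenable \'etale groupoid, and it has a $C^*$-diagonal whose spectrum is connected and one-dimensional.
\end{corintro}

Theorem~\ref{thm:main} also shows that non-free actions, although harder to analyze, produce no additional classifiable algebras. For instance, the crossed products of Joseph's actions, which are classifiable by \cite{GGGKN}, are also crossed products of free, almost finite actions. We do not address the problem, posed in \cite{GGGKN}, of characterizing $\cZ$-stability for a given action. We also do not know whether $G$ can be taken to be finitely generated.

We outline the proof. As in \cite{CHS}, we use that an acyclic, torsion-free, amenable group has the $K$-theory of the trivial group. If such a group acts on a one-dimensional continuum $X$, then the $K$-theory of the crossed product is governed by the groups $H_p(G;H^1(X))$. We want these to be $K_1(A)$ for $p=0$, to be $K_0(A)/\Z[1_A]$ for $p=1$, and to vanish for $p\geq2$. The pairing with traces is then given by rotation numbers.

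It is not hard to prescribe the module $M=H^1(X)$ and the rotation numbers if $X$ is allowed to be a bundle of infinite-dimensional tori. The difficulty is that the exterior powers $\Lambda^kM$ then appear in the cohomology. Some of the resulting classes would be fatal: independent rotations of two circles through $\theta$ and $\theta'$ give a $K_0$-class of trace $\theta\theta'$, which survives in every trace-preserving extension. In Section~\ref{sec:range} we use malnormal cyclic subgroups of a wreath product to choose $M$ so that no such class occurs. The remaining unwanted classes are removed by alternating two operations infinitely often. One lowers the dimension of the space to one (Section~\ref{sec:dim}), and the other kills a free abelian group of classes in $K_1$ (Section~\ref{sec:torus}). Both create new classes, but these again form a free abelian group, so that the process can go on. The trace simplex is fixed at the outset (Section~\ref{sec:acyclic}) and never changes.

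\section{Preliminaries}\label{sec:prelim}

We write $B^{(I)}$ for the direct sum of copies of a group $B$ indexed by $I$, and $B\wr G=B^{(G)}\rtimes G$. The trivial group counts as cyclic. Cohomology of spaces is \v{C}ech cohomology with integer coefficients, so $H^1(X)$ is the group of homotopy classes in $C(X,\T)$. Our references for group homology and sheaf cohomology are \cite{Bro} and \cite{Bre}.

\subsection{Systems and extensions}

A \emph{system} $S=(G,X)$ is an action of a countably infinite, torsion-free, locally solvable group $G$ on a nonempty compact metrizable space $X$. This class of groups is closed under countable direct sums, countable increasing unions and wreath products. We write $M_G(X)$ for the simplex of invariant probability measures. Since $G$ is amenable, $S$ is minimal if and only if every element of $M_G(X)$ has full support. A minimal, uniquely ergodic system is called \emph{strictly ergodic}.

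An \emph{extension} $(G,X)\to(G',X')$ consists of an inclusion $G\leq G'$ and a $G$-equivariant continuous surjection $X'\to X$. It induces a continuous affine map $M_{G'}(X')\to M_G(X)$. A sequence of extensions $(G_n,X_n)\to(G_{n+1},X_{n+1})$ has a \emph{limit} $(G,X)=(\bigcup_nG_n,\varprojlim X_n)$. Freeness and minimality pass to limits, and
\[
M_G(X)=\varprojlim M_{G_n}(X_n).
\]

\begin{lma}\label{lem:product}
Let $(B,Y)$ be a uniquely ergodic system with invariant measure $\nu$, let $I$ be a countable set, and let $X$ be compact and metrizable. Let $B^{(I)}$ act on $Y^I\times X$, coordinatewise on $Y^I$ and trivially on $X$. Then every invariant probability measure has the form $\nu^I\times\mu$.
\end{lma}

\begin{proof}
Let $m$ be invariant, let $i\in I$, and let $\varphi$ be a continuous function which does not depend on the $i$-th coordinate. The image of $\varphi\, m$ under the $i$-th coordinate map is a $B$-invariant complex measure, hence a multiple of $\nu$. Thus this coordinate has distribution $\nu$ and is independent of all the others taken together.
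\end{proof}

Consequently, if $(B,Y)$ is free and strictly ergodic and $(G,X)$ is free and minimal, then the \emph{product} $(G\times B,X\times Y)$ and the \emph{wreath product} $(B\wr G,Y^G\times X)$ are free and minimal extensions of $(G,X)$ inducing bijections on invariant measures.

\subsection{Acyclicity}

A compact space is \emph{acyclic} if it has the cohomology of a point. If $Y$ is acyclic, then $H^*(X)\to H^*(X\times Y)$ is an isomorphism for every compact $X$, by the Vietoris--Begle theorem. Countable products and inverse limits of acyclic spaces are acyclic.

A group $B$ is \emph{acyclic} if $H_p(B;\Z)=0$ for all $p\geq1$. If $L$ is an acyclic normal subgroup of $G$ acting trivially on a $G$-module $D$, then the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:HS}
H_*(G;D)\cong H_*(G/L;D).
\end{equation}
Hence acyclic groups are closed under extensions. They are also closed under increasing unions, and thus under direct sums and wreath products.

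\subsection{The homology of a system}

Let $C$ be a cochain complex of $G$-modules which is bounded below, and let $F_*$ be the bar resolution of $\Z$ over $\Z[G]$. The hyperhomology $\cH_*(G;C)$ is the homology of the total complex whose term of degree $n\in\Z$ is $\bigoplus_{p-q=n}F_p\otimes_GC^q$. It is functorial in the pair $(G,C)$, commutes with direct limits, and has the usual long exact sequences.

\begin{lma}\label{lem:hyper}
Let $G$ and $C$ be as above.
\begin{enumerate}
\item A morphism of pairs which induces isomorphisms on all the groups $H_p(G;H^q(C))$ induces an isomorphism on $\cH_*$.
\item If $H_p(G;H^q(C))=0$ for all $p\geq2$ and all $q$, then for every $q\in\Z$ there is a natural exact sequence
\[
0\to H_0(G;H^q(C))\to\cH_{-q}(G;C)\to H_1(G;H^{q+1}(C))\to0.
\]
\item If $H^q(C)=0$ for $q\leq0$, then there are natural maps $H_{n+1}(G;H^1(C))\to\cH_n(G;C)$. They are isomorphisms if also $H^q(C)=0$ for $q\geq2$. Under the hypothesis of (2), the map for $n=0$ is an isomorphism.
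\end{enumerate}
\end{lma}

\begin{proof}
The complex $C$ is the increasing union of its canonical truncations $C_{\leq q}$, which vanish for small $q$. The quotient $C_{\leq q}/C_{\leq q-1}$ is quasi-isomorphic to $H^q(C)$ placed in degree $q$, so its $\cH_n$ is $H_{n+q}(G;H^q(C))$. Part (1) follows from the five lemma. In (2), this quotient has hyperhomology only in degrees $-q$ and $1-q$, while $C_{\leq q-1}$ has none below degree $1-q$. Thus all connecting maps vanish, which gives the sequence. The maps in (3) are induced by $C_{\leq1}\to C$, and their properties follow from the same exact sequences.
\end{proof}

For a system $S=(G,X)$, let $\widetilde C(X)$ be the Alexander--Spanier cochain complex of $X$ modulo the constants in degree zero. It computes reduced cohomology. We set
\[
\cH_n(S)=\cH_n(G,X)=\cH_n(G;\widetilde C(X)).
\]
These groups are functorial for extensions. They commute with limits of systems, by continuity of \v{C}ech cohomology and Lemma~\ref{lem:hyper}(1). If $X$ is connected and $\dim(X)\leq1$, then
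\begin{equation}\label{eq:curve}
\cH_n(G,X)=H_{n+1}(G;H^1(X)).
\end{equation}
Given a $G$-equivariant map $X'\to X$, we write $\cH^{\rel}_*$ for the hyperhomology of the mapping cone of $\widetilde C(X)\to\widetilde C(X')$. There is an exact sequence
\begin{equation}\label{eq:les}
\cdots\to\cH^{\rel}_{n+1}\to\cH_n(G,X)\to\cH_n(G,X')\to\cH^{\rel}_n\to\cdots.
\end{equation}

\begin{df}\label{df:tame}
A system $(G,X)$ is \emph{admissible} if it is free and minimal, $G$ is acyclic, $X$ is connected, and $H^1(X)$ is a free abelian group. An extension $S\to S'$ of admissible systems is \emph{tame} if
\begin{enumerate}
\item it induces a bijection on invariant measures,
\item $\cH_n(S)\to\cH_n(S')$ is an isomorphism for all $n\geq0$, and
\item the cokernel of $\cH_{-1}(S)\to\cH_{-1}(S')$ is free abelian.
\end{enumerate}
The \emph{kernel} of a tame extension is the kernel of the map in (3).
\end{df}

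A tame extension with kernel $J$, followed by one with trivial kernel, is tame with kernel $J$. We will repeatedly use that the union of a chain $0=D_0\subseteq D_1\subseteq\cdots$ of abelian groups with free successive quotients is free.

\subsection{Modules of cyclic type}

Let $G$ be a torsion-free group. Let $D$ be a $G$-module, and let $d_i\in D$ and $g_i\in G\setminus\{1\}$ be given for $i$ in some index set. Let $D'$ be the module obtained from $D$ by adjoining generators $w_i$ subject to the relations $(g_i-1)w_i=d_i$. Right multiplication by $g_i-1$ is injective on $\Z[G]$, with cokernel $\Z[G/\langle g_i\rangle]$. Hence there is an exact sequence
\begin{equation}\label{eq:adjoin}
0\to D\to D'\to\bigoplus\nolimits_i\Z[G/\langle g_i\rangle]\to0.
\end{equation}

\begin{df}
A $G$-module is of \emph{cyclic type} if it is the union of submodules $0=D_0\subseteq D_1\subseteq\cdots$ such that each $D_{j+1}/D_j$ is a direct sum of modules $\Ind_C^G(E)$, where $C\leq G$ is cyclic and the $C$-module $E$ is free as an abelian group.
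\end{df}

\begin{lma}\label{lem:cyclic}
Let $G$ be a torsion-free group.
\begin{enumerate}
\item If $D$ is of cyclic type, then $H_p(G;D)=0$ for $p\geq2$, and $H_1(G;D)$ is free abelian.
\item Let $k\geq1$, and let $I$ be a $G$-set in which any $k$ distinct points have cyclic common stabilizer. Let $E$ be a $G$-module which is free as an abelian group. Then $E\otimes\Lambda^k\Z[I]$ is a direct sum of induced modules as in the definition, one for each orbit of $k$-element subsets of $I$.
\end{enumerate}
\end{lma}

\begin{proof}
(1) By Shapiro's lemma, $H_p(G;\Ind_C^G(E))$ vanishes for $p\geq2$, and it is a subgroup of $E$ for $p=1$. This gives the first claim, together with exact sequences
\[
0\to H_1(G;D_j)\to H_1(G;D_{j+1})\to H_1(G;D_{j+1}/D_j)
\]
whose last terms are free. The second claim follows.

(2) The setwise stabilizer $C$ of a $k$-element subset is virtually cyclic and torsion-free, hence cyclic. The summand corresponding to its orbit is induced from the $C$-module $E$, twisted by a sign.
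\end{proof}

\section{Actions of acyclic groups on acyclic spaces}\label{sec:acyclic}

The goal of this section is to realize every metrizable Choquet simplex by a free minimal system in which both the group and the space are acyclic (Theorem~\ref{thm:simplex}). We start from two known results. The first is obtained in \cite{DPS1} from a uniquely ergodic minimal diffeomorphism of an odd sphere.

\begin{thm}[Deeley--Putnam--Strung]\label{thm:DPS}
There is a minimal, uniquely ergodic homeomorphism of an infinite, acyclic, compact metrizable space.
\end{thm}

A group $B$ is \emph{binate} if for every finitely generated subgroup $H\leq B$ there are a homomorphism $\phi\colon H\to B$ and an element $s\in B$ such that $b=s\phi(b)s^{-1}\phi(b)^{-1}$ for all $b\in H$.

\begin{thm}[Berrick \cite{Ber}]\label{thm:binate}
Binate groups are acyclic.
\end{thm}

\begin{prop}\label{prop:BY}
There is a free, strictly ergodic system $(B,Y)$ with $B$ and $Y$ acyclic. Moreover, there is a continuous function $h\colon Y\to[0,1]$ which maps the invariant measure $\nu$ to the Lebesgue measure $\lambda$.
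\end{prop}

\begin{proof}
Let $(B_1,Y_1)$, with $B_1=\Z$, be given by Theorem~\ref{thm:DPS}. It is free, since it is minimal and $Y_1$ is infinite. Suppose that $(B_n,Y_n)$ is free and strictly ergodic, with $B_n$ solvable and $Y_n$ acyclic. Let $D_n\leq B_n^{\Z}$ consist of the sequences $(b_i)_{i\in\Z}$ which are trivial for all sufficiently negative $i$ and constant for all sufficiently positive $i$. Set
\[
B_{n+1}=D_n\rtimes\Z\quad\text{and}\quad Y_{n+1}=Y_n^{\Z}\times Y_1.
\]
Here $D_n$ acts coordinatewise on $Y_n^{\Z}$ and trivially on $Y_1$, while the generator $s$ of $\Z$ shifts sequences to the left and acts on $Y_1$ by the given homeomorphism. The group $B_{n+1}$ is countable, solvable and torsion-free, and $Y_{n+1}$ is acyclic. The action is free: elements outside $D_n$ move the $Y_1$-coordinate, and nontrivial elements of $D_n$ move one of the others. It is strictly ergodic, because this already holds for the subgroup $B_n\wr\Z$. The coordinate $0$ defines an extension $(B_n,Y_n)\to(B_{n+1},Y_{n+1})$.

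The limit $(B,Y)$ is free and strictly ergodic, and $Y$ is acyclic. For $b\in B_n$, let $\phi(b)\in D_n$ be equal to $b$ in the coordinates $i\geq1$ and trivial elsewhere. Then $b=s\phi(b)s^{-1}\phi(b)^{-1}$. Thus $B$ is binate, and hence acyclic.

To find $h$, take continuous functions $f_n\colon Y\to[0,1]$ separating points, and set $f=\sum_n2^{-n}a_nf_n$, where the $a_n$ are independent and uniformly distributed in $[0,1]$. For $y\neq y'$, we almost surely have $f(y)\neq f(y')$. Since $\nu$ has no atoms, Fubini's theorem gives a choice of $(a_n)_n$ for which $f_*\nu$ has no atoms. Let $h$ be the composition of $f$ with the distribution function of $f_*\nu$.
\end{proof}

We fix $B$, $Y$, $\nu$ and $h$ for the rest of the paper, and set $\Gamma=B^{(\N)}$. The next proof is a dynamical version of Thomsen's construction \cite{Tho} of simple limits of interval algebras with prescribed traces.

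\begin{thm}\label{thm:simplex}
For every nonempty metrizable Choquet simplex $\Delta$, there is a free minimal system $(\Gamma,Y_\Delta)$ such that $Y_\Delta$ is acyclic and $M_\Gamma(Y_\Delta)\cong\Delta$.
\end{thm}

\begin{proof}
Let $\mathcal P$ be the simplex of probability measures on $[0,1]$. By \cite{LL}, $\Delta$ is the inverse limit of a sequence of finite-dimensional simplices. Each of these is an affine retract of $\mathcal P$, by means of point masses and a partition of unity. Hence $\Delta\cong\varprojlim(\mathcal P,\kappa_n)$ for some continuous affine maps $\kappa_n\colon\mathcal P\to\mathcal P$. Set
\[
\kappa_n'(m)=(1-2^{-n})\kappa_n(m)+2^{-n}\lambda.
\]
All these maps are contractions for the total variation norm, and $\kappa_n'$ is uniformly within $2^{1-n}$ of $\kappa_n$. Therefore the limits $m_n'=\lim_k\kappa_n'\cdots\kappa_{k-1}'(m_k)$ exist uniformly in $(m_n)_n\in\varprojlim(\mathcal P,\kappa_n)$. They define a continuous affine map into $\varprojlim(\mathcal P,\kappa_n')$, whose inverse is given by the symmetric formula. So $\Delta\cong\varprojlim(\mathcal P,\kappa_n')$.

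For $s,t\in[0,1]$, set
\[
\varphi_n(s,t)=\min\big\{r\in[0,1]\colon\kappa_n'(\delta_t)([0,r])\geq s\big\}.
\]
The quantile function $\varphi_n(\cdot,t)$ maps $\lambda$ to $\kappa_n'(\delta_t)$. Since $\kappa_n'(\delta_t)\geq2^{-n}\lambda$, it is $2^n$-Lipschitz and surjective. Weak convergence of measures implies almost everywhere convergence of quantile functions, so $\varphi_n$ is jointly continuous.

Let $B^n$ act freely on $Y^n\times[0,1]$, coordinatewise on $Y^n$ and trivially on $[0,1]$. The maps
\[
(y_1,\ldots,y_{n+1},t)\mapsto\big(y_1,\ldots,y_n,\varphi_n(h(y_{n+1}),t)\big)
\]
are $B^n$-equivariant, so they define a sequence of extensions. Its limit $(\Gamma,Y_\Delta)$ is free, and $Y_\Delta$ is acyclic. By Lemma~\ref{lem:product}, the invariant measures at stage $n$ are the measures $\nu^n\times m$ with $m\in\mathcal P$, and $\nu^{n+1}\times m$ is mapped to $\nu^n\times\kappa_n'(m)$. Thus $M_\Gamma(Y_\Delta)\cong\Delta$. Every measure $\nu^n\times\kappa_n'(m)$ has full support, so the limit is minimal.
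\end{proof}

\section{Torus extensions}\label{sec:torus}

In this section we turn extensions of modules into extensions of systems, and use them to kill prescribed classes in $\cH_{-1}$ (Theorem~\ref{thm:kill}). The first step is a skew product with a torus, which is usually not minimal. To restore minimality we add an acyclic group acting through a limit of coboundaries, in the spirit of \cite{GW}.

\begin{constr}\label{con:torus}
Let $S=(G,X)$ be admissible, and let
\[
0\to C(X,\T)\to\cE\xrightarrow{\ p\ }M\to0
\]
be an exact sequence of $G$-modules, where $M$ is countable and free as an abelian group. Let $X'$ be the space of pairs $(x,\chi)\in X\times\Hom(\cE,\T)$ such that $\chi$ restricts on $C(X,\T)$ to evaluation at $x$. We give it the topology of pointwise convergence and the action $g(x,\chi)=(gx,\chi\circ g^{-1})$. A splitting of $p$ as a map of abelian groups identifies $X'$ with $X\times\Hom(M,\T)$, and the torus $\Hom(M,\T)$ acts on $X'$ by translation.

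For $z\in\cE$, set $\hat z(x,\chi)=\chi(z)$. The map $z\mapsto\hat z$ is a homomorphism of $G$-modules $\cE\to C(X',\T)$ which extends the pullback from $X$. By the K\"unneth formula, $H^*(X')\cong H^*(X)\otimes\Lambda^*M$. The span of the products of elements of $H^*(X)$ with at most $k$ classes $[\hat z]$ is $G$-invariant, and the successive quotients of this filtration are the $G$-modules
\begin{equation}\label{eq:graded}
H^*(X)\otimes\Lambda^kM,\qquad k\geq0.
\end{equation}

Choose homomorphisms $\omega_j\colon M\to\Z$, for $j\in\N$, such that every nonzero $m\in M$ satisfies $\omega_j(m)\neq0$ for infinitely many $j$. Set
\[
L=B^{(G\times\N)},\qquad G^\sharp=L\rtimes G,\qquad X^\sharp=Y^{G\times\N}\times X'.
\]
An element $b$ of the summand of $L$ with index $(g,j)$ acts on $X^\sharp$ as follows. It replaces the coordinate $y=y_{g,j}$ by $by$, and it translates the $X'$-coordinate by the character
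\[
m\mapsto\exp\big(2\pi i\,\omega_j(g^{-1}m)\,(h(by)-h(y))\big).
\]
This defines commuting actions of the summands. Let $G$ act on $X^\sharp$ diagonally, permuting the coordinates of $Y^{G\times\N}$. Then $k\in G$ conjugates the action of the summand $(g,j)$ to that of $(kg,j)$. We obtain a system $S^\sharp=(G^\sharp,X^\sharp)$, and extensions $S\to(G,X')\to S^\sharp$. Note that the group $G^\sharp$ depends only on $G$.
\end{constr}

\begin{prop}\label{prop:torus}
The system $S^\sharp$ is admissible, and $S\to S^\sharp$ induces a bijection on invariant measures. The map $\cH_*(G,X')\to\cH_*(S^\sharp)$ is an isomorphism.
\end{prop}

\begin{proof}
Elements outside $L$ move the $X$-coordinate, and nontrivial elements of $L$ move a $Y$-coordinate. So the action is free.

Let $\mu^\sharp$ be an invariant measure, with image $\mu\in M_G(X)$. By Lemma~\ref{lem:product}, its image in $Y^{G\times\N}\times X$ is $\nu^{G\times\N}\times\mu$. A dense subspace of $C(X^\sharp)$ is spanned by the functions $\varphi\hat z$, where $z\in\cE$ and $\varphi$ depends only on the $X$-coordinate and on finitely many $Y$-coordinates. Suppose that $p(z)\neq0$. Choose $j$ such that $k=\omega_j(p(z))$ is nonzero and $\varphi$ does not depend on $y=y_{1,j}$. The function $\psi=\varphi\,\hat z\,e^{-2\pi ikh(y)}$ is invariant under the summand of $L$ with index $(1,j)$. Hence the image of $\psi\,\mu^\sharp$ under the coordinate $y$ is $c\nu$ for some scalar $c$, and
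\[
\int\varphi\hat z\,d\mu^\sharp=c\int_Ye^{2\pi ikh}\,d\nu=c\int_0^1e^{2\pi iks}\,ds=0.
\]
It follows that $\mu^\sharp$ is the product of $\nu^{G\times\N}\times\mu$ with the Haar measure of the torus. Conversely, every such product is invariant. These measures have full support, so $S^\sharp$ is minimal.

Since $Y^{G\times\N}$ is acyclic, the projection $\pi\colon X^\sharp\to X'$ induces an isomorphism in cohomology. In particular $X^\sharp$ is connected, and $H^1(X^\sharp)\cong H^1(X)\oplus M$ is free. For $l\in L$, scaling the exponents above by a parameter in $[0,1]$ gives a homotopy from $\pi\circ l$ to $\pi$. Thus $L$ acts trivially on $H^*(X^\sharp)$. As $L$ is acyclic, so is $G^\sharp$, and the last assertion follows from \eqref{eq:HS} and Lemma~\ref{lem:hyper}(1).
\end{proof}

\begin{thm}\label{thm:kill}
Let $S=(G,X)$ be an admissible system with $\dim(X)\leq1$, and let $J$ be a free abelian subgroup of $\cH_{-1}(S)$. Then $S$ has a tame extension with kernel $J$ and acting group $G^\sharp$.
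\end{thm}

\begin{proof}
By \eqref{eq:curve}, we have $\cH_{-1}(S)=H_0(G;H^1(X))$. Choose functions $z_i\in C(X,\T)$ representing a basis of $J$, and fix $t\in G\setminus\{1\}$. Let $\cE$ be obtained from $C(X,\T)$ by adjoining generators $w_i$ with $(t-1)w_i=z_i$. By \eqref{eq:adjoin}, we may apply Construction~\ref{con:torus} with $M=\bigoplus_i\Z[G/\langle t\rangle]$. In view of Proposition~\ref{prop:torus}, it remains to study the sequence \eqref{eq:les} for $X'\to X$.

The mapping cone has cohomology $D^q=H^q(X')/H^q(X)$. Thus $D^0=0$ and $D^1=M$. By \eqref{eq:graded}, the module $D^q$ has a finite filtration with quotients $H^{q-k}(X)\otimes\Lambda^kM$, for $k\geq1$. All cohomology groups of $X$ are free, so $D^q$ is of cyclic type by Lemma~\ref{lem:cyclic}(2). Lemma~\ref{lem:cyclic}(1) and Lemma~\ref{lem:hyper}(2) now show that $\cH_n^{\rel}=0$ for $n\geq1$, that
\[
\cH_0^{\rel}=H_1(G;M)=\bigoplus\nolimits_i\Z,
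\]
and that $\cH^{\rel}_{-1}$ is free, being an extension of the free group $H_1(G;D^2)$ by the free group $H_0(G;M)$.

By naturality of the maps in Lemma~\ref{lem:hyper}(3), the boundary map $\cH_0^{\rel}\to\cH_{-1}(S)$ is, up to sign, the connecting map of the sequence
\[
0\to H^1(X)\to H^1(X')\to M\to0.
\]
Since $(t-1)[\hat w_i]=[z_i]$, it sends the $i$-th generator to the class of $z_i$, up to sign. So it is injective with image $J$. Exactness of \eqref{eq:les} finishes the proof.
\end{proof}

\section{Reduction to dimension one}\label{sec:dim}

We now show that every admissible system has a one-dimensional tame extension (Theorem~\ref{thm:flat}). Recall that a compact metrizable space $X$ has $\dim(X)\leq1$ if and only if the invertible elements are dense in $C(X)$; see \cite[Proposition~1.7]{Rie}. We make one function at a time approximately invertible, by replacing each of its zeros with a circle.

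\begin{lma}\label{lem:blowup}
Let $S=(G,X)$ be an admissible system. Let $Z\subseteq X$ be a closed set which is null for all invariant measures, and let $\sigma\colon X\setminus Z\to\T$ be continuous. Set
\[
X_\sigma=\big\{(x,(s_g)_g)\in X\times\T^G\colon s_g=\sigma(g^{-1}x)\text{ whenever }x\notin gZ\big\},
\]
with the action $k(x,(s_g)_g)=(kx,(s_{k^{-1}g})_g)$. If this action is minimal, then $S\to(G,X_\sigma)$ is a tame extension with trivial kernel, and $H^1(X)\to H^1(X_\sigma)$ is injective with free cokernel.
\end{lma}

\begin{proof}
The set $X_\sigma$ is closed and invariant, and the action on it is free. The fibre of the projection $\pi\colon X_\sigma\to X$ over $x$ is the torus with coordinates indexed by $\{g\in G\colon x\in gZ\}$. Hence $X_\sigma$ is connected. Moreover, $\pi$ is one-to-one over the complement of the null set $GZ$, so it induces a bijection on invariant measures.

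For a finite set $F\subseteq G$ of size $k\geq1$, put $Z_F=\bigcap_{g\in F}gZ$. The product of the classes $[s_g]\in H^1(X_\sigma)$, for $g\in F$, defines a section of the sheaf $R^k\pi_*\Z$ supported on $Z_F$. These sections give a morphism
\[
\bigoplus_{|F|=k}\Z_{Z_F}\to R^k\pi_*\Z,
\]
where $\Z_{Z_F}$ is the constant sheaf on $Z_F$, extended by zero. It is an isomorphism, since the stalks of $R^k\pi_*\Z$ are the cohomology groups of the fibres. Likewise, $\pi_*\Z=\Z$. As $X$ is compact, we get
\[
H^j(X;R^k\pi_*\Z)=\bigoplus_{|F|=k}H^j(Z_F)\qquad\text{for }j\geq0\text{ and }k\geq1.
\]
Being torsion-free, $G$ acts freely on its nonempty finite subsets. So it permutes these summands freely, and all these modules are induced from the trivial subgroup.

Filter a complex computing $H^*(X_\sigma)$ by the canonical truncations of $R\pi_*\Z$, as in the construction of the Leray spectral sequence. If we use Godement resolutions, then this is a filtration by complexes of $G$-modules. Its initial term computes $H^*(X)$. For $k\geq1$, its $k$-th quotient $C_k$ satisfies $H^q(C_k)=H^{q-k}(X;R^k\pi_*\Z)$. Modules induced from the trivial subgroup have no higher homology, so Lemma~\ref{lem:hyper}(2) gives
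\[
\cH_n(G;C_k)=0\ \text{ for }n>-k,\qquad\text{and}\qquad\cH_{-1}(G;C_1)=H^0(Z).
\]
By the long exact sequences and passage to the limit over $k$, it follows that $\cH_n^{\rel}=0$ for $n\geq0$, and that $\cH^{\rel}_{-1}=H^0(Z)=C(Z,\Z)$. The latter group is free abelian. Now \eqref{eq:les} gives conditions (2) and (3) of Definition~\ref{df:tame}, and triviality of the kernel. Finally, the exact sequence of low-degree terms
\[
0\to H^1(X)\to H^1(X_\sigma)\to\bigoplus\nolimits_{g\in G}H^0(gZ)
\]
proves the last assertion, and shows that $H^1(X_\sigma)$ is free.
\end{proof}

\begin{lma}\label{lem:invertible}
Let $S=(G,X)$ be admissible, let $\varphi\in C(X)$, and let $\varepsilon>0$. Then there is a tame extension $S\to(G\times B,X')$ with trivial kernel such that $H^1(X)\to H^1(X')$ is injective with free cokernel, and the pullback of $\varphi$ is within $\varepsilon$ of an invertible element of $C(X')$.
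\end{lma}

\begin{proof}
Set $(G_1,X_1)=(G\times B,X\times Y)$. This system is admissible. The extension $S\to(G_1,X_1)$ induces isomorphisms on invariant measures, on cohomology, and on $\cH_*$; for the last one, use \eqref{eq:HS} and Lemma~\ref{lem:hyper}(1). Put
\[
\delta=\varepsilon/5,\qquad\psi(x,y)=\varphi(x)+\delta h(y),\qquad Z=\psi^{-1}(0).
\]
The invariant measures on $X_1$ have the form $\mu\times\nu$, and $h_*\nu$ has no atoms. So $Z$ is null for all of them. In particular $Z$ is nowhere dense, and $X_*=X_1\setminus G_1Z$ is a dense $G_\delta$ set. Since $X_1$ is connected and infinite, $X_*$ meets every nonempty open set in infinitely many points.

We will perturb $\psi/|\psi|$ near $Z$ so that Lemma~\ref{lem:blowup} applies. Fix countable bases of nonempty open sets for $X_1$ and for the finite powers of $\T$. List as $(F_j,U_j,O_j)$, for $j=1,2,\ldots$, all triples in which $F_j\subseteq G_1$ is finite and nonempty, $U_j$ is a basic open set meeting $\bigcap_{g\in F_j}gZ$, and $O_j\subseteq\T^{F_j}$ is a basic open set. Recursively choose $x_j\in U_j\cap X_*$ such that
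\[
|\psi(g^{-1}x_j)|<\delta/j\quad\text{for all }g\in F_j,
\]
and such that the finite sets $F_j^{-1}x_j$ are pairwise disjoint. By freeness, the points $g^{-1}x_j$ are all distinct. They form a closed discrete subset of $X_1\setminus Z$, disjoint from $\{|\psi|\geq\delta\}$. By Tietze's theorem, there is a continuous function $a\colon X_1\setminus Z\to\R$, vanishing on $\{|\psi|\geq\delta\}$, such that $\sigma=e^{ia}\psi/|\psi|$ satisfies
\begin{equation}\label{eq:oscillate}
\big(\sigma(g^{-1}x_j)\big)_{g\in F_j}\in O_j\quad\text{for all }j.
\end{equation}

Set $X'=(X_1)_\sigma$. We claim that the points lying over $X_*$ are dense in $X'$. Let $(x,s)\in X'$, let $F'\subseteq G_1$ be finite, and put $F=\{g\in F'\colon x\in gZ\}$. By \eqref{eq:oscillate}, or by density of $X_*$ if $F$ is empty, there are points $x'\in X_*$ arbitrarily close to $x$ for which $\sigma(g^{-1}x')$ is arbitrarily close to $s_g$ for all $g\in F$. For $g\in F'\setminus F$, the same holds by continuity of $\sigma$ at $g^{-1}x$. This proves the claim. A nonempty closed invariant subset of $X'$ projects onto $X_1$, so it contains the one-point fibres over $X_*$. Hence $X'$ is minimal, and Lemma~\ref{lem:blowup} applies.

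On $X'$, the coordinate function $s_1$ agrees with $\psi/|\psi|$ wherever $|\psi|\geq\delta$. Therefore the invertible function $(|\psi|+\delta)s_1$ is within $3\delta$ of $\psi$, and within $4\delta$ of $\varphi$.
\end{proof}

\begin{thm}\label{thm:flat}
Every admissible system $(G,X)$ has a tame extension $(G\times\Gamma,X^\flat)$ with trivial kernel and with $\dim(X^\flat)\leq1$.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:invertible} repeatedly to obtain a sequence of extensions $(G\times B^n,X_n)$. Once $X_n$ is constructed, fix a countable dense subset of $C(X_n)$. By a diagonal enumeration, we can arrange that for each $\varphi$ in this set and each $k\geq1$, the lemma is applied at some later stage to the pullback of $\varphi$, with $\varepsilon=1/k$.

Let $(G\times\Gamma,X^\flat)$ be the limit. The invertible elements are dense in $C(X^\flat)$, so $\dim(X^\flat)\leq1$. At each step, the maps on $H^1$ and on $\cH_{-1}$ are injective with free cokernel. Thus $H^1(X^\flat)$ is free, and $\cH_{-1}(G,X)\to\cH_{-1}(G\times\Gamma,X^\flat)$ is injective with free cokernel. The remaining conditions in Definition~\ref{df:tame} pass directly to the limit.
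\end{proof}

\section{Realization of the invariant}\label{sec:range}

This section contains the proof of Theorem~\ref{thm:main}. We first construct a module with prescribed homology whose higher exterior powers are of cyclic type. Throughout, we set
\[
V=B\wr\Gamma\qquad\text{and}\qquad G_0=V\times V.
\]
Both groups are torsion-free, locally solvable and acyclic.

\begin{lma}\label{lem:malnormal}
There are nontrivial elements $v_0,v_1,\ldots$ of $V$ such that any two distinct points of the $V$-set $\bigsqcup_jV/\langle v_j\rangle$ have trivial common stabilizer.
\end{lma}

\begin{proof}
Write elements of $V$ as pairs $(f,g)$, where $g\in\Gamma$ and $f\colon\Gamma\to B$ is finitely supported. The product is $(f,g)(f',g')=(f\cdot f'(g^{-1}\,\cdot\,),gg')$. For $w=(f,g)$ with $g\neq1$, define $\pi_w\colon\Gamma\to B$ by
\[
\pi_w(x)=\cdots f(gx)\,f(x)\,f(g^{-1}x)\cdots.
\]
Only finitely many factors are nontrivial. For $n\geq1$, we have $\pi_{w^n}(x)=\pi_w(x)$ and $\pi_{w^{-n}}(x)=\pi_w(x)^{-1}$. Conjugating $w$ by $(a,1)$ replaces $f(x)$ with $a(x)f(x)a(g^{-1}x)^{-1}$, and so leaves $\pi_w$ unchanged. Conjugating by $(1,c)$ replaces $\pi_w$ with $\pi_w(c^{-1}\,\cdot\,)$.

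Fix nontrivial elements $b\in B$ and $\gamma\in\Gamma$. Let $v_j=(f_j,\gamma)$, where $f_j$ takes the value $b^{j+1}$ at $1$ and is trivial elsewhere. Then $\pi_{v_j}$ equals $b^{j+1}$ on $\langle\gamma\rangle$ and is trivial elsewhere.

It suffices to show that if $vv_i^mv^{-1}=v_j^n$ with $m,n\neq0$, then $i=j$ and $v\in\langle v_i\rangle$. Write $v=(a,c)$. Comparing the functions $\pi$ of the two sides gives $c\in\langle\gamma\rangle$ and $b^{i+1}=b^{\pm(j+1)}$, so $i=j$. After multiplying $v$ on the right by a power of $v_i$, we may assume that $c=1$. Then $m=n$, and $(a,1)$ commutes with $v_i^m$. This forces the finite support of $a$ to be invariant under $\gamma^m$. Hence $a$ is trivial.
\end{proof}

We set $u=(v_0,1)\in G_0$. Recall that $H_1(\langle u\rangle;M)$ is the group $M^u$ of fixed elements of a module $M$. We say that $m\in M^u$ \emph{represents} its image in $H_1(G_0;M)$.

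\begin{lma}\label{lem:module}
Let $Q$ and $K$ be countable abelian groups. Then there is a countable $G_0$-module $M$, free as an abelian group, with the following properties.
\begin{enumerate}
\item $H_0(G_0;M)=K$, $H_1(G_0;M)=Q$, and $H_p(G_0;M)=0$ for $p\geq2$.
\item For every $k\geq2$, the module $\Lambda^kM$ is of cyclic type.
\item Let $D$ be a $G_0$-module, and let $f\colon Q\to D$ be a group homomorphism whose values are fixed by $\{1\}\times V$. Then there is an exact sequence of $G_0$-modules $0\to D\to\cE\to M\to0$ such that each $q\in Q$ is represented by an element of $M^u$ having a lift $z\in\cE$ with $(u-1)z=f(q)$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $P$ be the $V$-module with generators $e_0,e_1,\ldots$ and relations
\[
(v_0-1)e_0=0\qquad\text{and}\qquad(v_j-1)e_j=e_{j-1}\ \text{ for }j\geq1.
\]
Write $Q=F/R$ with $F$ a countable free abelian group, and fix a basis $\mathcal R$ of $R$. Choose pairwise distinct elements $v_{r,j}$ among $v_0,v_1,\ldots$, for $r\in\mathcal R$ and $j\geq1$. Let $N_Q$ be obtained from the free $V$-module $\Z[V]\otimes F$ by adjoining generators $w_{r,j}$ with relations
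\[
(v_{r,j}-1)w_{r,j}=w_{r,j-1},\qquad\text{where }w_{r,0}=1\otimes r.
\]
By \eqref{eq:adjoin}, the modules $P$ and $N_Q$ have increasing filtrations, indexed by $j$, whose associated graded modules are permutation modules $\Z[I_P]$ and $\Z[I_Q]$. In particular, they are free as abelian groups. In each of the $V$-sets $I_P$ and $I_Q$, stabilizers are cyclic, and two distinct points have trivial common stabilizer by Lemma~\ref{lem:malnormal}.

In both presentations, the relations are linearly independent over $\Z[V]$, as one sees by considering the largest index $j$ occurring in a linear combination. So the presentations are free resolutions of length one. Pass to coinvariants in these resolutions. For $P$, the first relation becomes zero, and the others become $-e_0,-e_1,\ldots$. Hence the only nonzero homology group of $P$ is $H_1(V;P)=\Z$, and it is generated by the image of $e_0\in H_1(\langle v_0\rangle;P)$. For $N_Q$, the relations become the linearly independent elements $-w_{r,j-1}$. Hence the only nonzero homology group of $N_Q$ is $H_0(V;N_Q)=Q$. We write $[n]\in Q$ for the class of $n\in N_Q$.

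Define $N_K$ and $I_K$ in the same way, and set
\[
M=(P\otimes N_Q)\oplus(\Z[V]\otimes N_K),
\]
where the two factors of $G_0$ act on the respective tensor factors. The K\"unneth formula gives (1), and shows that $e_0\otimes n\in M^u$ represents $[n]$.

The tensor product filtration of $M$ has associated graded module $\Z[I]$, where
\[
I=(I_P\times I_Q)\sqcup(V\times I_K).
\]
Two distinct points of $I_P\times I_Q$ differ in some coordinate, so their common stabilizer is a cyclic subgroup of one factor of $G_0$. The points of $V\times I_K$ have cyclic stabilizers themselves. Thus Lemma~\ref{lem:cyclic}(2) applies to $I$ for every $k\geq2$. The filtration of $M$ splits over $\Z$, so the induced filtration of $\Lambda^kM$ has associated graded module $\Lambda^k\Z[I]$, each graded piece being spanned by a union of orbits of $k$-element subsets. This proves (2).

For (3), denote by $a_0,a_1,\ldots$ the relations of $P$. Tensoring its resolution with $N_Q$ gives an exact sequence of $G_0$-modules
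\[
0\to\bigoplus\nolimits_j\Z[V]a_j\otimes N_Q\to\bigoplus\nolimits_j\Z[V]e_j\otimes N_Q\to P\otimes N_Q\to0.
\]
Map the first term to $D$ by sending $va_0\otimes n$ to $(v,1)f([n])$, for $v\in V$, and by sending the summands with $j\geq1$ to zero. This map is $G_0$-equivariant by the assumption on $f$. Let $\cE$ be the direct sum of the resulting pushout and $\Z[V]\otimes N_K$. Since $a_0=(v_0-1)e_0$, the image $z$ of $e_0\otimes n$ in the pushout satisfies $(u-1)z=f([n])$.
\end{proof}

Next we compute the invariant of the crossed product in dimension one. For a free system $(G,X)$, the tracial states on $C(X)\rtimes G$ are exactly the states $\tau_\mu$ obtained by composing the canonical conditional expectation with a measure $\mu\in M_G(X)$.

\begin{lma}\label{lem:Ktheory}
Let $(G,X)$ be a free system such that $G$ is acyclic, $X$ is connected, $\dim(X)\leq1$, and $H_p(G;H^1(X))=0$ for $p\geq2$. Then $K_1(C(X)\rtimes G)\cong H_0(G;H^1(X))$, and there is an exact sequence
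\[
0\to\Z[1]\to K_0(C(X)\rtimes G)\xrightarrow{\ \partial\ }H_1(G;H^1(X))\to0
\]
with the following property. Let $g\in G\setminus\{1\}$, $z\in C(X,\T)$ and $\theta\in C(X,\R)$ satisfy $g\cdot z=e^{2\pi i\theta}z$. If $\partial(y)$ is the image of $[z]\in H_1(\langle g\rangle;H^1(X))$, then
\[
\mu\mapsto\tau_\mu(y)-\int_X\theta\,d\mu
\]
is a constant function on $M_G(X)$, with integer value.
\end{lma}

\begin{proof}
The space $X$ is an inverse limit of connected finite graphs, so $K^0(X)=\Z$ and $K^1(X)=H^1(X)$. Amenable groups satisfy the Baum--Connes conjecture with coefficients \cite{HK}. As $G$ is torsion-free, the skeleta of its classifying space therefore give a spectral sequence
\[
E^2_{p,q}=H_p(G;K_q(C(X)))\ \Longrightarrow\ K_{p+q}(C(X)\rtimes G),
\]
which is natural for inclusions of subgroups; see \cite{Kas,DL,Kra}. By our assumptions, it is concentrated in the columns $p=0,1$, and $E^2_{1,q}=0$ for even $q$. This gives the formula for $K_1$ and the exact sequence.

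For the subgroup $\langle g\rangle$, the spectral sequence reduces to the Pimsner--Voiculescu sequence
\[
0\to\Z[1]\to K_0(C(X)\rtimes\langle g\rangle)\to H^1(X)^g\to0.
\]
By the rotation number formula of Pimsner \cite{Pim} and Exel \cite{Exe}, the value of $\tau_\mu$ on a preimage of $[z]$ is congruent to $\int\theta\,d\mu$ modulo $\Z$. This holds up to a universal sign, which we absorb into $\partial$. By naturality, $y$ differs from the image of such a preimage by a multiple of $[1]$. So the function in the statement is integer-valued. Being affine, it is constant.
\end{proof}

We now have all the ingredients for the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Starting from $G_0=V\times V$, define
\[
G_{n+1}=G_n^\sharp\times\Gamma=\big(B^{(G_n\times\N)}\rtimes G_n\big)\times\Gamma,\qquad\text{and}\qquad G=\bigcup\nolimits_nG_n.
\]
The group $G$ is countable, torsion-free, locally solvable and acyclic.

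Let $A$ be a stably finite classifiable $C^*$-algebra. Then $\Delta=T(A)$ is a nonempty metrizable Choquet simplex. Set
\[
Q=K_0(A)/\Z[1_A]\qquad\text{and}\qquad K=K_1(A),
\]
and let $\bar\rho\colon Q\to\Aff(\Delta)/\Z$ be the map induced by $\rho_A$.

\smallskip
\emph{Step 1: the traces.} Apply Theorem~\ref{thm:simplex} to $\Delta$ and to the one-point simplex $\mathrm{pt}$. The group $V=B\wr\Gamma$ acts freely and minimally on the acyclic spaces
\[
W_1=Y^\Gamma\times Y_\Delta\qquad\text{and}\qquad W_2=Y^\Gamma\times Y_{\mathrm{pt}}.
\]
By Lemma~\ref{lem:product}, the product $S_0=(G_0,W_1\times W_2)$ is admissible, and we may identify $M_{G_0}(W_1\times W_2)=M_V(W_1)=\Delta$.

The integration map $C(W_1,\R)\to\Aff(\Delta)$ is surjective. Indeed, its range is dense because it contains the constants and separates points. Its range is closed because its adjoint is the isometric inclusion of the invariant signed measures. Composing $\rho_A$ with a linear right inverse which fixes the constants, we get a homomorphism $\theta\colon K_0(A)\to C(W_1,\R)$ such that
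\begin{equation}\label{eq:theta}
\theta([1_A])=1\qquad\text{and}\qquad\int\theta(x)\,d\mu=\rho_A(x)(\mu)
\end{equation}
for all $x\in K_0(A)$ and $\mu\in\Delta$. Define $f\colon Q\to C(W_1\times W_2,\T)$ by $f(x+\Z[1_A])=e^{2\pi i\theta(x)}$. Its values are fixed by $\{1\}\times V$.

\smallskip
\emph{Step 2: the initial extension.} Let $M$ and $\cE$ be given by Lemma~\ref{lem:module} for $Q$, $K$ and $f$. Apply Construction~\ref{con:torus} to $S_0$ and $\cE$, obtaining systems $(G_0,X')$ and $S_0^\sharp$. Since $W_1\times W_2$ is acyclic, we have $H^k(X')=\Lambda^kM$ as $G_0$-modules. By Lemmas~\ref{lem:module} and~\ref{lem:cyclic}(1), the hypothesis of Lemma~\ref{lem:hyper}(2) holds for $\widetilde C(X')$. We conclude that
\begin{enumerate}
\item[(a)] $\cH_n(G_0,X')=0$ for $n\geq1$;
\item[(b)] the natural map $Q=H_1(G_0;H^1(X'))\to\cH_0(G_0,X')$ is an isomorphism;
\item[(c)] $K$ embeds into $\cH_{-1}(G_0,X')$, with free quotient $H_1(G_0;\Lambda^2M)$.
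\end{enumerate}
By Proposition~\ref{prop:torus}, the admissible system $S_0^\sharp$ has the same groups $\cH_*$, and its simplex of invariant measures is $\Delta$.

\smallskip
\emph{Step 3: removing the free part.} Let $S_1=(G_1,X_1)$ be obtained from $S_0^\sharp$ by Theorem~\ref{thm:flat}. It is admissible, $\dim(X_1)\leq1$, and $K$ embeds into $\cH_{-1}(S_1)$ with free quotient. Suppose that $S_n=(G_n,X_n)$ has these three properties. Write $\cH_{-1}(S_n)=K\oplus J_n$, with $J_n$ free. Apply Theorem~\ref{thm:kill} to $J_n$, and then Theorem~\ref{thm:flat}. The result is a tame extension
\[
S_n\to S_{n+1}=(G_{n+1},X_{n+1})
\]
with kernel $J_n$, and $S_{n+1}$ has the same three properties.

Let $S=(G,X)$ be the limit. It is free and minimal, and $M_G(X)=\Delta$. The space $X$ is infinite and connected, and it is an inverse limit of spaces of dimension at most one. So $\dim(X)=1$. Each $J_n$ is killed at the next stage, and therefore $\cH_{-1}(S)=K$. The groups $\cH_n$ with $n\geq0$ have not changed since Step~2. By \eqref{eq:curve}, we obtain
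\[
H_0(G;H^1(X))=K,\qquad H_1(G;H^1(X))=Q,
\]
and $H_p(G;H^1(X))=0$ for $p\geq2$. By (b) and the naturality in Lemma~\ref{lem:hyper}(3), the second identification is induced by the extension $(G_0,X')\to(G,X)$.

\smallskip
\emph{Step 4: classification.} Set $A'=C(X)\rtimes G$. The group $G$ is elementary amenable, and free actions of countably infinite elementary amenable groups on finite-dimensional compact metrizable spaces are almost finite \cite[Theorem~A]{KN}. Crossed products of free, minimal, almost finite actions are $\cZ$-stable \cite[Theorem~12.4]{Ker}. The algebra $A'$ is also unital, separable and nuclear, it is simple by \cite{AS}, and it satisfies the UCT by \cite{Tu}. Hence it is classifiable.

We have $T(A')=\Delta$. By Lemma~\ref{lem:Ktheory}, we have $K_1(A')\cong K_1(A)$, and $\partial$ identifies $K_0(A')/\Z[1_{A'}]$ with $Q$. We claim that the map $Q\to\Aff(\Delta)/\Z$ induced by $\rho_{A'}$ is $\bar\rho$. Let $q=x+\Z[1_A]\in Q$, and take $z\in\cE$ as in Lemma~\ref{lem:module}(3). The pullback of $\hat z$ to $X$ satisfies
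\[
u\cdot\hat z=e^{2\pi i\theta(x)}\hat z,
\]
and its class in $H_1(\langle u\rangle;H^1(X))$ is mapped to $q\in H_1(G;H^1(X))$. The claim now follows from Lemma~\ref{lem:Ktheory} and \eqref{eq:theta}.

Finally, consider the group
\[
\Pi=\big\{(q,a)\in Q\times\Aff(\Delta)\colon\bar\rho(q)=a+\Z\big\}.
\]
The map $x\mapsto(x+\Z[1_A],\rho_A(x))$ is an isomorphism $K_0(A)\to\Pi$. It sends $[1_A]$ to $(0,1)$, and it turns $\rho_A$ into the second coordinate projection. By the claim, the same is true for $A'$. Thus $A$ and $A'$ have isomorphic invariants, and $A\cong C(X)\rtimes G$ by the classification theorem.
\end{proof}

Corollary~\ref{cor:Z} follows because the algebras it mentions are stably finite and classifiable. For Corollary~\ref{cor:groupoid}, take the transformation groupoid of the action in Theorem~\ref{thm:main}. It is principal, so $C(X)$ is a $C^*$-diagonal in $C(X)\rtimes G$.

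\end{document}
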